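\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\be}{\mathbf{B}_{\mathrm{e}}}
\newcommand{\bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
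\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}

\title{The structure of the category of $B$-pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Qp$. We show that the category of all $B$-pairs of $G_K$ with coefficients in $\overline{\mathbf{Q}}_p$ is equivalent to an explicit category of filtered quiver representations. The $p$-adic representations correspond to the admissible objects. In particular, these categories depend only on $[K:\Qp]$. The proof rests on a one-relator presentation of the unipotent radical of the Tannakian group of $\be$-representations, and on the construction of simple $\be$-representations with arbitrary behaviour over $\bdr$.
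\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $K$ be an extension of $\Qp$ of finite degree $n$, let $E=\overline{\mathbf{Q}}_p$, and let $\Sigma$ be the set of embeddings of $K$ into $E$. Our representations have coefficients in $E$, which means that they are defined over some finite extension of $\Qp$. By the theorem of Colmez and Fontaine \cite{CF} and the $p$-adic monodromy theorem (see \cite{Ber02}), de Rham representations of $G_K$ are classified by linear algebra: a Weil--Deligne representation, together with an admissible filtration.

Berger \cite{Ber08} embedded all representations of $G_K$ in the category of $B$-pairs $W=(W_e,W_{dR}^+)$, which he proved to be equivalent to that of $(\varphi,\Gamma)$-modules over the Robba ring. In the de Rham case, the $\be$-representation $W_e$ encodes the Weil--Deligne representation and the lattice $W_{dR}^+$ encodes the filtration. Outside that case, Colmez \cite{Col} and Nakamura \cite{Nak09} classified the trianguline objects of rank $2$, and Liu \cite{Liu} proved duality and an Euler characteristic formula for the groups of extensions.

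The purpose of this article is to describe the whole category by linear algebra. A \emph{monodromy module} is a finite dimensional vector space $M=\bigoplus_v M_v$, graded by an explicit set with a shift $v\mapsto v(1)$. It carries linear maps $x_{w,v,i}:M_v\to M_w$, and an operator $\nu_\sigma$ on an associated space $M_\sigma$ for each $\sigma\in\Sigma$. These data are nilpotent and satisfy
\[
\sum_{\sigma}\tr_v(\nu_\sigma)=\sum_{w,i}x_{v(1),w,i}\circ x_{w,v,i}.
\]
A monodromy module with filtrations on the $M_\sigma$ has a degree, and hence there is a notion of admissibility. The definitions are in \S\ref{submod}. They involve only the abstract field $E$ and the integer $n$.

\begin{thA}
The category of $B$-pairs is equivalent to the category of filtered monodromy modules. The equivalence preserves rank and degree, and $W_{dR}^+$ corresponds to the filtered spaces $M_\sigma$. It restricts to an equivalence between all $p$-adic representations of $G_K$ and the admissible filtered monodromy modules.
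\end{thA}

For de Rham objects, the relation above reduces to the usual relation between Frobenius and monodromy (example \ref{exdr}). Since neither $K$ nor $p$ appears in the definitions, we get the following consequence.

\begin{thB}
Let $K/\Qp$ and $K'/\mathbf{Q}_{p'}$ be finite extensions of the same degree. Fix a field isomorphism $\overline{\mathbf{Q}}_p\simeq\overline{\mathbf{Q}}_{p'}$ and a bijection between the two sets of embeddings. There is a semilinear equivalence between the categories of $B$-pairs of $G_K$ and of $G_{K'}$, which restricts to an equivalence between the categories of Galois representations. It preserves ranks, degrees and the conjugacy classes of the Sen operators, as well as the properties of being Hodge--Tate, de Rham or trianguline.
\end{thB}

By contrast, an isomorphism of groups $G_K\simeq G_{K'}$ that preserves Hodge--Tate representations comes from an isomorphism of fields (Mochizuki and Hoshi, see \cite{Hos}).

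Theorem A has two ingredients. The first concerns the Tannakian group $\Pi=U\rtimes R$ of the category of $\be$-representations, where $U$ is pro-unipotent and $R$ is pro-reductive. Extension of scalars to $\bdr$ defines for each $\sigma$ a nilpotent element $N_\sigma\in\Lie\Pi$, with image $e_\sigma$ in $\Lie R$. In \S\ref{sublevi} we define $R$-modules $P$ and $C_\sigma$ with explicit multiplicities, and elements $c_\sigma\in C_\sigma$. Let $\pr$ be the projection to the part on which $R$ acts by the cyclotomic character.

\begin{thC}
After conjugating and rescaling the $N_\sigma$, the Lie algebra of $U$ is generated by $P$ and the $C_\sigma$, subject to the single relation
\[
\sum_\sigma\pr(c_\sigma)+[\omega]=0,
\]
where $\omega\in P\hot P$ is alternating and nondegenerate, and $N_\sigma=e_\sigma+c_\sigma$.
\end{thC}

This describes $B$-pairs in terms of semisimple $\be$-representations, compatibly with tensor products. The second ingredient says that there are enough simple objects.

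\begin{thD}
Every representation of $G_K$ on a free $E\otimes_{\Qp}\bdr^+$-module of finite nonzero rank is isomorphic to $\bdr^+\otimes_{\Qp}V$, for some $p$-adic representation $V$ such that $\be\otimes_{\Qp}V$ is simple.
\end{thD}

These results have definite limits. We do not determine the group $R$. In theorem A, the simple $\be$-representations with given invariants are only counted and labelled. The equivalence of theorem A therefore depends on choices, and we do not claim that it respects tensor products or analytic families.

The methods have well known models. The proof of theorem C follows the successive approximation that Demushkin, Serre and Labute used for pro-$p$ groups \cite{Lab}, in the language of Hain's relative completions \cite{Hai}. Quadratic normal forms of the same kind are known for K\"ahler groups \cite{GM} and for $2$-Calabi--Yau algebras \cite{BGV}. The additional task here is to put the $N_\sigma$ in normal form at the same time, and for this we use Slodowy slices. Theorem D is an analogue of the Deligne--Simpson problem. We detect simplicity at a generic point of an annulus, an idea that goes back to Dwork and Robba \cite{DR}.

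\section{Reminders and complements}

This chapter collects what we need about lattices in $\bdr$-representations and about Galois cohomology. The cyclotomic character $\chi$ has Sen weight $1$.

\subsection{$B$-pairs as filtered objects}

A $B$-pair consists of a finite free $E\otimes_{\Qp}\be$-module $W_e$ with a continuous semilinear action of $G_K$, called a $\be$-representation, and of a stable $E\otimes_{\Qp}\bdr^+$-lattice $W_{dR}^+$ in $W_{dR}=\bdr\otimes_{\be}W_e$. Let $\cA$ be the category of $\be$-representations. It is a rigid abelian tensor category, by \cite[lemme 2.1.4]{Ber08} and \cite[\S1.1]{Nak09}. We write $E(1)$ for the $B$-pair attached to $\chi$, and also for its underlying object of $\cA$.

\begin{defi}
Let $\cL$ be the category of finite dimensional graded $E$-vector spaces $\Delta=\bigoplus_{c\in E/\ZZ}\Delta_c$ with a nilpotent operator $N$ that preserves each $\Delta_c$. A \emph{filtration} on $\Delta$ consists, for each $c$, of an increasing, exhaustive and separated family $(\Fil_\alpha)_{\alpha\in c}$ of $N$-stable subspaces of $\Delta_c$. We put $\gr_\alpha=\Fil_\alpha/\Fil_{\alpha-1}$.
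\end{defi}

Thus $\cL$ is the category of representations of $\Lambda=T\times\mathbf{G}_a$, where $T$ is diagonalizable with character group $E/\ZZ$. We have $H^1(\Lambda,\Delta)=\Delta^T/N\Delta^T$.

\begin{prop}\label{local}
For $\sigma\in\Sigma$, the category of $E\otimes_{\sigma,K}\bdr$-representations of $G_K$ is tensor equivalent to $\cL$. Stable lattices correspond functorially to filtrations. The Sen operator of a lattice is conjugate to the operator that acts by $\alpha+N$ on $\gr_\alpha$.
\end{prop}

\begin{proof}
This is Fontaine's classification \cite[\S3]{Fon}. For integral Sen weights, the equivalence is the functor $\mathrm{D}_{\mathrm{pdR}}$; see \cite[\S\S3.1--3.2]{BHS} for coefficients and lattices. We recall the reduction to that case.

If $Y$ is a lattice, then $Y/tY$ decomposes according to the classes of its Sen weights modulo $\ZZ$. If $Y_1$ and $Y_2$ are two different summands, then no Tate twist of $\Hom(Y_1,Y_2)$ has a zero weight, so none has Galois cohomology. The decomposition therefore lifts uniquely to $Y$, and there are no maps between different classes. Finally, every $\alpha\in E$ is the weight of a character, and this character is trivial over $\bdr$ exactly when $\alpha\in\ZZ$. The proposition follows by twisting.
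\end{proof}

We obtain exact tensor functors $\Delta_\sigma:\cA\to\cL$. \emph{A $B$-pair is the same as an object $A$ of $\cA$ with a filtration on each $\Delta_\sigma(A)$.} It is de Rham if and only if every $\Delta_\sigma(A)$ is trivial.

The $B$-pairs of rank $1$ are the $W(\delta)$, for a unique continuous character $\delta:K^\times\to E^\times$ \cite[theorem 1.45]{Nak09}. If $\det W=W(\delta)$, let $\deg W=v_K(\delta(\pi_K))\in\QQ$, where $\pi_K$ is a uniformizer and $v_K(\pi_K)=1$. Multiplying the lattice of $W(\delta)$ by $t$ at $\sigma$ multiplies $\delta$ by $\sigma$ \cite[\S2]{Nak09}, and so adds $1$ both to the degree and to the weight at $\sigma$. Hence
\[
t_N(W_e)=\deg W-\sum_{\sigma,\alpha}\alpha\dim\gr_\alpha\Delta_\sigma(W_e)\in E
\]
depends only on $W_e$. It is additive in exact sequences, and
\begin{equation}\label{twist}
t_N(A(1))=t_N(A)-n\rk A .
\end{equation}

Berger's equivalence \cite[\S2.2]{Ber08} and Kedlaya's slope filtration theorem \cite{Ked} give the following criterion.

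\begin{prop}\label{etale}
The category of $p$-adic representations is equivalent to the category of $B$-pairs $W$ such that $\deg W=0$ and such that every subobject of $W_e$, with the induced filtrations, has degree $\geq0$.
\end{prop}

\subsection{Cohomology}

Let $H^i(W)$ be the Galois cohomology of the complex $W_e\oplus W_{dR}^+\to W_{dR}$. The next theorem is due to Liu \cite{Liu}; for this formulation, see \cite[\S5]{Nak13}.

\begin{theo}\label{liu}
The spaces $H^i(W)$ are finite dimensional and vanish for $i>2$. Their Euler characteristic is $-n\rk W$, and there is a functorial isomorphism $H^2(W)\simeq\Hom(W,E(1))^\vee$.
\end{theo}

For $A\in\cA$, we have $H^1(G_K,A)=\Ext^1_\cA(\mathbf{1},A)$, and similarly over $\bdr$. Let $Q(A)$ be the cokernel of the map
\[
H^1(G_K,A)\to\bigoplus_\sigma H^1(\Lambda,\Delta_\sigma(A)).
\]

\begin{prop}\label{coh}
If $A\in\cA$, then:
\begin{enumerate}
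\item $\Ext^2_\cA(\mathbf{1},A)=0$ and $\dim H^1(G_K,A)=n\rk A+\dim A^{G_K}$;
\item $Q(A)\simeq\Hom_\cA(A,E(1))^\vee$, functorially in $A$;
\item for each $\sigma$, the map $H^1(\Lambda,\Delta_\sigma(E(1)))\to Q(E(1))$ is bijective.
\end{enumerate}
\end{prop}

\begin{proof}
By the theorems of Tate and Sen, a lattice has no Galois cohomology in degrees $\geq2$. It has none at all if its integral weights are $\geq1$. It has the same cohomology as the ambient $\bdr$-representation if its integral weights are $\leq0$.

Make $A$ into a $B$-pair $W$ whose integral weights are all $0$. Then $H^i(W)=H^i(G_K,A)$, and the filtrations force $\Hom(W,E(1))=0$. Theorem \ref{liu} gives $H^2(G_K,A)=0$ and the dimension formula. The functor $\Ext^1_\cA(\mathbf{1},-)$ is therefore right exact, which proves (1).

Next, choose representatives for $E/\ZZ$, with $1$ representing $\ZZ$, and let the filtrations jump only at these representatives. This defines a $B$-pair $W$ that is functorial in $A$. We have $H^2(W)=Q(A)$ and $\Hom(W,E(1))=\Hom_\cA(A,E(1))$, whence (2).

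Finally, give $A=E(1)$ the weight $0$ at $\sigma$ and the weight $1$ at the other embeddings. Then $H^2(W)$ is the cokernel of the map in (3), and $\Hom(W,E(1))=0$. The map is thus a surjection between two lines.
\end{proof}

\section{The Tannakian group}

In this chapter we deduce theorem C from proposition \ref{coh}.

\subsection{Local monodromy}\label{sublevi}

Each $\Delta_\sigma$ defines a fibre functor on $\cA$ over $E$. These fibre functors are isomorphic, since torsors under affine group schemes over an algebraically closed field are trivial \cite{Wib}. We identify them, and get an affine group scheme $\Pi$ with $\cA=\mathrm{Rep}(\Pi)$, together with homomorphisms $\iota_\sigma:\Lambda\to\Pi$. We are free to conjugate $\iota_\sigma$ and to rescale $N$: this affects neither the filtrations nor the conjugacy classes of the Sen operators.

By \cite{HM}, we can write $\Pi=U\rtimes R$ with $U$ pro-unipotent and $R$ pro-reductive, and conjugate $\iota_\sigma$ so that $T_\sigma=\iota_\sigma(T)$ lies in $R$. Let $\uu=\uu^1\supset\uu^2\supset\cdots$ be the closed lower central series of $\uu=\Lie U$. The image of $N$ under $\iota_\sigma$ is
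\[
N_\sigma=e_\sigma+\nu_\sigma,\qquad e_\sigma\in(\Lie R)^{T_\sigma},\quad\nu_\sigma\in\uu^{T_\sigma}.
\]

By an \emph{$R$-module} we mean a product of simple representations of $R$, with the product topology. Maps are continuous, and exact sequences of $R$-modules split. The simple representations of $R$ are the simple objects of $\cA$. We write $\chi$ for the character of $R$ on $E(1)$; it is trivial on each $T_\sigma$. If $Y$ is an $R$-module, then $\pr:Y\to Y_\chi$ is the projection to its $\chi$-isotypic part.

\begin{lemm}
Each $e_\sigma$ belongs to an $\mathfrak{sl}_2$-triple $(e_\sigma,h_\sigma,f_\sigma)$ in $(\Lie R)^{T_\sigma}$, where the zero triple is allowed.
\end{lemm}

\begin{proof}
In an algebraic quotient of $R$, the centralizer of $T_\sigma$ is reductive; let $\mathfrak{z}$ be its Lie algebra. By the Jacobson--Morozov theorem, the elements $h\in[e_\sigma,\mathfrak{z}]$ with $[h,e_\sigma]=2e_\sigma$ form a nonempty affine space, and each of them determines a unique triple. A directed inverse limit of nonempty finite dimensional affine spaces is nonempty.
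\end{proof}

For an $R$-module $Y$, let $Y^{\sigma}$ be the kernel of $f_\sigma$ on $Y^{T_\sigma}$. We have
\begin{equation}\label{slice}
Y^{T_\sigma}=Y^{\sigma}\oplus e_\sigma Y^{T_\sigma},\qquad \pr(e_\sigma Y)=0 .
\end{equation}
Let $C_\sigma=\prod_S(S^{\sigma})^\vee\otimes S$, where $S$ runs over the simple $R$-modules, and let $c_\sigma\in C_\sigma^{\sigma}$ be the tautological element. Evaluation at $c_\sigma$ identifies $\Hom_R(C_\sigma,Y)$ with $Y^{\sigma}$. The element $z_\sigma=\pr(c_\sigma)$ spans $(C_\sigma)_\chi$. We put $C=\bigoplus_\sigma C_\sigma$.

\begin{lemm}\label{pairing}
For every $R$-module $Y$, the map $u\mapsto\pr(u\otimes c_\sigma)$ is a bijection from the kernel of $e_\sigma$ on $Y^{T_\sigma}$ onto $(Y\hot C_\sigma)_\chi$.
\end{lemm}

\begin{proof}
Both sides commute with products, so we may assume that $Y$ is simple. Only the factor of $C_\sigma$ indexed by $S=Y^\vee(1)$ contributes. Up to a nonzero scalar, the map is then $u\mapsto\langle u,-\rangle\in(S^{\sigma})^\vee$. Its source is the annihilator of $e_\sigma S^{T_\sigma}$ in the dual of $S^{T_\sigma}$, so it is bijective by \eqref{slice}.
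\end{proof}

\begin{lemm}\label{normal}
Let $k\geq1$ and suppose that $\nu_\sigma\in\uu^{\sigma}+(\uu^k)^{T_\sigma}$. Conjugating $\iota_\sigma$ by an element of $\exp((\uu^k)^{T_\sigma})$, we can arrange that $\nu_\sigma\in\uu^{\sigma}$, without changing $\nu_\sigma$ modulo $\uu^k$ or $\pr(\nu_\sigma)$ modulo $\uu^{k+1}$.
\end{lemm}

\begin{proof}
By \eqref{slice}, there is $u\in(\uu^k)^{T_\sigma}$ with $\nu_\sigma-[e_\sigma,u]\in\uu^{\sigma}$. Conjugation by $\exp(u)$ replaces $\nu_\sigma$ with $\nu_\sigma-[e_\sigma,u]$ modulo $\uu^{k+1}$, and $\pr[e_\sigma,u]=0$. We repeat this with $k+1,k+2,\dots$ and pass to the limit.
\end{proof}

From now on we assume that $\nu_\sigma\in\uu^{\sigma}$ for all $\sigma$. There is then a unique $R$-linear map $j:C\to\uu$ with $j(c_\sigma)=\nu_\sigma$. Let $P$ be the cokernel of $j:C\to\uu/\uu^2$.

\begin{lemm}\label{abel}
After rescaling the $N_\sigma$, the kernel of $j:C\to\uu/\uu^2$ is the line spanned by $z=\sum_\sigma z_\sigma$. If $Y$ is a finite dimensional $R$-module, then
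\begin{equation}\label{mult}
\dim\Hom_R(P,Y)=n\dim Y+\dim Y^R+\dim Y_\chi-\sum_\sigma\dim\Delta_\sigma(Y)^\Lambda .
\end{equation}
\end{lemm}

\begin{proof}
Since $R$ is pro-reductive, $H^i(\Pi,A)=H^i(\uu,A)^R$ for $A\in\cA$. In particular $H^1(\Pi,Y)=\Hom_R(\uu/\uu^2,Y)$. By \eqref{slice} we have $H^1(\Lambda,\Delta_\sigma(Y))=\Hom_R(C_\sigma,Y)$, and the restriction maps are given by composition with $j$.

If $C'$ is the kernel in the statement, it follows that $\Hom_R(C',Y)=Q(Y)$. By proposition \ref{coh}(2), $C'$ is a line on which $R$ acts by $\chi$. It is thus spanned by some $\sum_\sigma\lambda_\sigma z_\sigma$, and every $\lambda_\sigma$ is nonzero by proposition \ref{coh}(3). We replace $N_\sigma$ by $\lambda_\sigma N_\sigma$ and $f_\sigma$ by $\lambda_\sigma^{-1}f_\sigma$, which does not change $(C_\sigma,c_\sigma)$. Formula \eqref{mult} follows from proposition \ref{coh}, because $H^0(\Lambda,-)$ and $H^1(\Lambda,-)$ have the same dimension.
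\end{proof}

\subsection{The relation}

We have $j(z)=\sum_\sigma\pr(\nu_\sigma)\in\uu^2$. The next lemma lets us remove from this element every bracket that involves $C$. Brackets of submodules are understood to be closed.

\begin{lemm}\label{correct}
Let $k\geq2$ and $y\in[\uu^{k-1},j(C)]_\chi$. We can conjugate each $\iota_\sigma$ by an element of $\exp((\uu^{k-1})^{T_\sigma})$ in such a way that $\nu_\sigma$ stays in $\uu^{\sigma}$ and is unchanged modulo $\uu^k$, while $j(z)$ is replaced by $j(z)+y$ modulo $\uu^{k+1}$.
\end{lemm}

\begin{proof}
The element $y$ lifts to $(\uu^{k-1}\hot C)_\chi$. By lemma \ref{pairing}, we can write $y=\sum_\sigma\pr[u_\sigma,\nu_\sigma]$ with $u_\sigma\in(\uu^{k-1})^{T_\sigma}$ and $[e_\sigma,u_\sigma]=0$. Since $2k-1\geq k+1$, conjugation by $\exp(u_\sigma)$ replaces $\nu_\sigma$ with $\nu_\sigma+[u_\sigma,\nu_\sigma]$ modulo $\uu^{k+1}$. Now apply lemma \ref{normal}.
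\end{proof}

These conjugations do not change $P$. Choose an $R$-linear section $s:P\to\uu$ of the projection $\uu\to P$. For an alternating tensor $\omega=\sum p\otimes q$ in $P\hot P$, put
\[
[s\omega]=\tfrac12\sum[s(p),s(q)].
\]
We have $\uu^2=[\uu,j(C)]+[s(P),s(P)]+\uu^3$. By lemma \ref{correct} with $k=2$, we may therefore assume that
\begin{equation}\label{quad}
j(z)+[s\omega]\in\uu^3
\end{equation}
for some alternating $\omega\in(P\hot P)_\chi$, which we now fix.

\begin{prop}\label{nondeg}
The tensor $\omega$ is \emph{nondegenerate}: for every $R$-module $Y$, the map $b\mapsto(b\otimes1)(\omega)$ is a bijection from $\Hom_R(P,Y)$ onto $(Y\hot P)_\chi$.
\end{prop}

\begin{proof}
We may assume that $Y=S$ is simple. Put $S'=S^\vee(1)$. The target of the map has the same dimension as $\Hom_R(P,S')$, which is finite. Since $S\mapsto S'$ is an involution, it is enough to prove injectivity for every $S$.

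Suppose that $b\neq0$ and $(b\otimes1)(\omega)=0$. Let $\uu$ act on the $R$-module $A=E(1)\oplus S'$ through
\[
\uu\to P\xrightarrow{\,b\,}S=\Hom(S',E(1)).
\]
This makes $A$ a nonsplit extension of $S'$ by $E(1)$ in $\cA$. Every morphism $A\to E(1)$ thus vanishes on $E(1)$. By proposition \ref{coh}(2), the map $Q(E(1))\to Q(A)$ is zero.

Choose $y\in\Hom_R(C,E(1))$ with $y(z)\neq0$. The $\nu_\sigma$ act by zero on $A$, so that $\bigoplus_\sigma H^1(\Lambda,\Delta_\sigma(A))=\Hom_R(C,A)$. By the previous paragraph, $y$ comes from a class in $H^1(\uu,A)^R$. In other words, there is an $R$-linear derivation $\partial:\uu\to A$ with $\partial\circ j=y$.

We have $\uu A\subset E(1)$ and $\uu E(1)=0$, so $\partial$ vanishes on $\uu^3$. Since $\omega$ is alternating,
\[
\partial[s\omega]=\sum b(p)\cdot\partial(s(q)),
\]
and this is zero because $(b\otimes1)(\omega)=0$. Applying $\partial$ to \eqref{quad} gives $y(z)=0$, a contradiction.
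\end{proof}

We can now prove theorem C, in the following form.

\begin{theo}\label{pres}
We can choose $s$, and conjugate each $\iota_\sigma$ by an element of $\exp(\uu^{T_\sigma})$, so that $\nu_\sigma\in\uu^{\sigma}$ and $j(z)+[s\omega]=0$. The map $(s,j)$ then identifies $\uu$ with the quotient of the free pro-nilpotent Lie algebra on $P\oplus C$ by the closed ideal generated by $z+[\omega]$.
\end{theo}

\begin{proof}
Suppose that $\varepsilon=j(z)+[s\omega]$ lies in $\uu^k$ for some $k\geq3$. It lies in $\uu_\chi$, and
\[
\uu^k=[\uu^{k-1},j(C)]+[\uu^{k-1},s(P)]+\uu^{k+1}.
\]
By proposition \ref{nondeg}, there are $y\in[\uu^{k-1},j(C)]_\chi$ and $b\in\Hom_R(P,\uu^{k-1})$ such that
\[
\varepsilon+y+\sum[b(p),s(q)]\in\uu^{k+1}.
\]
Apply lemma \ref{correct} to $y$, and replace $s$ by $s+b$. As $\omega$ is alternating and $2k-2\geq k+1$, the second operation adds $\sum[b(p),s(q)]$ to $[s\omega]$ modulo $\uu^{k+1}$. The new $\varepsilon$ therefore lies in $\uu^{k+1}$. The changes made at this step lie in $\uu^{k-1}$, so the process converges, and in the limit $\varepsilon=0$.

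We get an $R$-equivariant map from the quotient in the statement to $\uu$. It is bijective on abelianizations by lemma \ref{abel}. By proposition \ref{coh}(1), $H^2(\uu,S)^R=0$ for every simple $S$, so $H^2(\uu,E)=0$. A map of pro-nilpotent Lie algebras that is bijective on $H^1$ and injective on $H^2$ is an isomorphism, by the usual induction along the lower central series.
\end{proof}

\begin{coro}\label{reps}
The category $\cA$ is equivalent to the category of triples $(Y,\rho,(\nu_\sigma))$, where $Y$ is a finite dimensional $R$-module, $\rho\in\Hom_R(P,\End Y)$ and $\nu_\sigma\in(\End Y)^{\sigma}$, such that:
\begin{enumerate}
\item there is an $R$-stable flag of $Y$ each of whose steps is mapped into the previous one by $\rho(P)$ and by the $\nu_\sigma$;
\item $\sum_\sigma\pr(\nu_\sigma)+\sum\rho(p)\rho(q)=0$.
\end{enumerate}
The functor $\Delta_\sigma$ sends a triple to $Y$, graded by $T_\sigma$, with $N=e_\sigma+\nu_\sigma$.
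\end{coro}

\begin{proof}
A representation of $\Pi$ is a representation of $R$ with a compatible nilpotent action of $\uu$, and $\Hom_R(C_\sigma,\End Y)=(\End Y)^{\sigma}$.
\end{proof}

\section{Simple $\be$-representations}

In this chapter we prove theorem D. We first construct induced representations all of whose small deformations are simple over $\be$, and we then deform their Sen operators.

\subsection{Connections at a Gauss point}

If $F/K$ is finite, let $H_F$ be the kernel of $\chi$ on $G_F$, and let $\cR^r_F=\mathbf{B}^{\dagger,r}_{\mathrm{rig},F}$ be the ring of \cite[\S1.1]{Ber08}. For large $r$, it is a ring of Laurent series in a variable $X_F$ with coefficients in an unramified extension of $\Qp$. The valuation $V_{[r;r]}$ of \emph{loc.\ cit.}\ is Galois invariant and induces a Gauss norm on it.

Fix an embedding of the maximal unramified extension of $\Qp$ into $E$, and extend the coefficients of $\cR^r_F$ to the completion of $E$. Let $\cH_F$ be the completion of the fraction field for the Gauss norm; it depends on $r$. If $F/K$ is Galois, the inertia group $I_K$ acts on $\cH_F$ by $E$-linear isometries. The operator $\nabla=\log(\gamma)/\log\chi(\gamma)$ extends to a continuous derivation of $\cH_F$, which is a nonzero multiple of $d/dX_F$.

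Let $\cG_F\subset\cH_F$ be the closure of the additive group $\{\nabla y/y : y\in\cH_F^\times\}$. If $a\notin\cG_F$, then there is a constant $c>0$ such that
\begin{equation}\label{below}
|\nabla y+ay|\geq c|y|\quad\text{for all }y\in\cH_F .
\end{equation}
Let $\eta$ be a character of $G_F$. For large $r$, the matrix of $\nabla$ in a basis of its $(\varphi,\Gamma)$-module defines a class $a(\eta)\in\cH_F/\cG_F$. This class does not depend on the basis, and $a(\eta\eta')=a(\eta)+a(\eta')$.

\begin{lemm}\label{wild}
Suppose that $\eta$ has finite order and that $\eta(g)\neq1$ for some $g\in H_F$ in the wild inertia group. Then $a(\eta)\neq0$ for all large $r$.
\end{lemm}

\begin{proof}
Let $F'$ be the field cut out by $\eta$, and put $X=X_{F'}$. The element $g$ fixes the coefficients of $\cH_{F'}$. It acts on the field of norms of $F'$ by a wild automorphism, so $\epsilon=|g(X)/X-1|<1$ for large $r$. Taylor's formula gives, for $y\in\cH_{F'}$,
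\[
g(y)-y=\sum_{i\geq1}\frac{(g(X)-X)^i}{i}\cdot\frac{1}{(i-1)!}\Bigl(\frac{d}{dX}\Bigr)^{i-1}\frac{dy}{dX}.
\]
The operator $(d/dX)^m/m!$ has norm at most $|X|^{-m}$, and the sequence $\epsilon^i/|i|$ is bounded. Hence $|g(y)-y|\leq c'|\nabla y|$ for a constant $c'$.

A basis of the $(\varphi,\Gamma)$-module of $\eta$ gives an element $y_0\in\cH_{F'}^\times$ with $g(y_0)=\eta(g)^{-1}y_0$, and $a(\eta)$ is the class of $\nabla y_0/y_0$. For $y\in\cH_F^\times$, the above inequality applied to $yy_0$ reads
\[
|\eta(g)^{-1}-1|\leq c'\,|\nabla y/y+\nabla y_0/y_0| ,
\]
so that $\nabla y_0/y_0\notin\cG_F$.
\end{proof}

\begin{lemm}\label{radius}
Let $r$ be large in terms of $K$. Let $D^r$ be a finite projective $\cR^r_K$-module with an isomorphism $\varphi^*D^r\simeq D^{pr}$, and let $D$ be the resulting $\varphi$-module over the Robba ring. Every saturated sub-$\varphi$-module $D'$ of $D$ is generated by a direct summand of $D^r$.
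\end{lemm}

\begin{proof}
The module $D'$ is generated by a direct summand $D'_s$ of $D^s$, for some $s=p^mr$. Suppose that $m\geq1$. Then $D^s=\varphi^*D^{s/p}$, and $\varphi:\cR_K^{s/p}\to\cR_K^s$ is finite and free. Since $D'=\varphi^*D'$, the two pullbacks of $D'_s$ to $\cR^s_K\otimes_{\cR_K^{s/p}}\cR^s_K$ become equal when we pass to the Robba ring. This change of rings is injective, so the two direct summands are already equal. By faithfully flat descent, $D'_s$ is the pullback of a direct summand of $D^{s/p}$, and this summand generates $D'$. We conclude by induction on $m$.
\end{proof}

\subsection{Deformations of induced representations}

Let $V$ be a representation of $G_K$ over a large finite extension $E'$ of $\Qp$. It defines a point $0$ in the generic fibre of a framed deformation ring. The tangent space at $0$ is $Z^1(G_K,\ad V)$, and the point is smooth if $H^2(G_K,\ad V)=0$. We write $V_x$ for the representation attached to an $E'$-point $x$ near $0$.

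Over an affinoid neighbourhood of $0$, the $(\varphi,\Gamma)$-modules of the $V_x$ are the fibres of one finite projective module, which is defined at a fixed radius $r$ (see \cite{BC} and \cite[theorem 2.2.17]{KPX}). In particular, the Sen operators of $V_x$ are given near $0$ by matrices $\Theta_\sigma(x)$ that are analytic in $x$.

\begin{prop}\label{open}
Let $d\geq1$, and choose $d$ elements of $E$ for each $\sigma$. There is a representation $V$ of dimension $d$, whose Sen operators are semisimple with these eigenvalues, such that $\be\otimes V_x$ is simple in $\cA$ for all $x$ close enough to $0$.
\end{prop}

\begin{proof}
\emph{Step 1: a finite list of candidates.} Let $L/K$ be totally ramified of degree $d$, with Galois closure $F$. By class field theory, there is a character $\delta$ of $G_L$ with arbitrary prescribed Sen weights. We choose it so that $\Ind_L^K\delta$ has the required ones. If $\theta$ is a character of $G_L$ and $i:L\to F$ is a $K$-embedding, let $\theta_i$ be the corresponding character of $G_F$. On $\mathcal{O}_F^\times$ it is $\theta\circ n_i$, where $n_i=i^{-1}\circ\mathrm{N}_{F/i(L)}$.

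The derivative of $n_i$ is the transpose of $i$ for the trace forms over $\Qp$. If $i\neq i'$, then $(i-i')(L)$ is nonzero and consists of elements of trace zero, so it is not contained in $\Qp$. The derivatives of $n_i$ and $n_{i'}$ therefore differ on the kernel of $\mathrm{Tr}_{F/\Qp}$. Hence there is a principal unit $u$ of $F$ with $\mathrm{N}_{F/\Qp}(u)=1$ such that $n_i(u)/n_{i'}(u)$ has infinite order. By class field theory, $u$ comes from an element of $H_F$ in the wild inertia group.

Choose a character $\theta$ of finite order whose value on each of these finitely many ratios has order $>d^2$. Our candidates are the representations $\Ind_L^K(\delta\theta^k)$ for $0\leq k\leq d^2$.

\emph{Step 2: the choice of $V$.} Take $r$ large enough for the families attached to all the candidates, and for lemma \ref{wild} to apply to the characters $(\theta_i/\theta_{i'})^k$ with $i\neq i'$ and $1\leq k\leq d^2$. For each pair $i\neq i'$, the class $a(\delta_i/\delta_{i'})+k\,a(\theta_i/\theta_{i'})$ then vanishes for at most one $k$ between $0$ and $d^2$. Choose $k$ for which none of these classes vanishes, and put $V=\Ind_L^K(\delta\theta^k)$.

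Let $D_x$ be the extension of scalars to $\cH_F$ of the $(\varphi,\Gamma)$-module of $V_x$. It is a vector space of dimension $d$ with actions of $\nabla$ and $I_K$. The space $D_0$ is the direct sum of $d$ lines indexed by the embeddings $i$. These lines are stable under $\nabla$, and $I_K$ permutes them transitively because $L/K$ is totally ramified.

Lift a basis adapted to these lines to a basis of $D_x$ for $x$ near $0$. The matrix $G(x)$ of $\nabla$, and the matrix $A_g(x)$ of any given $g\in I_K$, are continuous in $x$. The matrix $G(0)$ is diagonal, and its entries $a_i$ satisfy $a_i-a_{i'}\notin\cG_F$ for $i\neq i'$.

\emph{Step 3: simplicity.} Suppose that $\be\otimes V_x$ is not simple, for a sequence of points $x$ that tends to $0$. By Berger's equivalence and lemma \ref{radius}, each $D_x$ has a nonzero proper subspace $Y_x$ that is stable under $\nabla$ and $I_K$.

After passing to a subsequence, the largest Pl\"ucker coordinate of $Y_x$ belongs to a fixed set $J$ of indices. Then $Y_x$ is the graph of a matrix $Z=Z(x)$, with entries of norm $\leq1$, over the coordinate subspace indexed by $J$. Write matrices in blocks according to $J$ and its complement. Stability under $\nabla$ says that
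\[
\nabla Z+G_{21}+G_{22}Z=Z(G_{11}+G_{12}Z).
\]
Hence $(\nabla+a_i-a_{i'})Z_{ii'}$ tends to $0$ for $i\notin J$ and $i'\in J$. By \eqref{below}, $Z$ tends to $0$. Stability under $g\in I_K$ says that
\[
A_{g,21}+A_{g,22}\,g(Z)=Z\bigl(A_{g,11}+A_{g,12}\,g(Z)\bigr),
\]
and in the limit $A_{g,21}(0)=0$. So $I_K$ preserves $J$, which contradicts transitivity.
\end{proof}

\begin{theo}\label{exist}
If $(\Delta_\sigma)_{\sigma\in\Sigma}$ are objects of $\cL$ of the same dimension $d\geq1$, then there is a simple $S\in\cA$ with $\Delta_\sigma(S)\simeq\Delta_\sigma$ for all $\sigma$.
\end{theo}

\begin{proof}
Choose a representative $\alpha_c$ of each class $c\in E/\ZZ$, and let $\Theta^0_\sigma$ act by $\alpha_c$ on $\Delta_{\sigma,c}$. Take $V$ as in proposition \ref{open}, with $\Theta_\sigma(0)=\Theta_\sigma^0$. The object $A=\be\otimes V$ is simple, so $\Hom_\cA(A,A(1))=0$ by \eqref{twist}. By theorem \ref{liu}, every $B$-pair $W$ with $W_e=\be\otimes\ad V$ has $H^2(W)=0$.

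Applying this to the lattice $\bdr^+\otimes\ad V$ shows that $0$ is a smooth point. Applying it to $t\bdr^+\otimes\ad V$ shows that the map
\[
Z^1(G_K,\ad V)\to H^1(G_K,\Cp\otimes_{\Qp}\ad V)\simeq\bigoplus_\sigma\operatorname{coker}(\ad\Theta^0_\sigma)
\]
is surjective. Here the isomorphism is given by Sen theory, and the composite is induced by the derivative of $(\Theta_\sigma(x))_\sigma$ at $0$. Therefore
\[
((g_\sigma)_\sigma,x)\mapsto(g_\sigma\Theta_\sigma(x)g_\sigma^{-1})_\sigma,\qquad g_\sigma\in\mathrm{GL}_d(E'),
\]
is a submersion at $(1,0)$.

It follows that there are points $x$, arbitrarily close to $0$, such that each $\Theta_\sigma(x)$ is conjugate to $\Theta^0_\sigma+\lambda N$ for a small $\lambda\neq0$. For such a point close enough to $0$, the object $S=\be\otimes V_x$ is simple. Its filtrations have at most one jump in each class modulo $\ZZ$, so proposition \ref{local} gives $\Delta_\sigma(S)\simeq\Delta_\sigma$.
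\end{proof}

For $\lambda\in E^\times$, let $\mu_\lambda$ be the unramified character of $K^\times$ with $\mu_\lambda(\pi_K)=\lambda$. Twisting a $B$-pair of rank $d$ by $W(\mu_\lambda)$ does not change $W^+_{dR}$ up to isomorphism, and adds $d\,v_K(\lambda)$ to $\deg$ and to $t_N$.

\begin{proof}[Proof of theorem D]
By proposition \ref{local} and theorem \ref{exist}, the given representation is $W_{dR}^+$ for some $B$-pair $W$ with $W_e$ simple. After an unramified twist we have $\deg W=0$, and proposition \ref{etale} applies.
\end{proof}

\section{Classification of $B$-pairs}

We now define the category of linear algebra data, and prove theorems A and B.

\subsection{Monodromy modules}\label{submod}

In this section, $\Sigma$ is used only as a set with $n$ elements. For each isomorphism class in $\cL$, fix a model $\Delta$, with an $\mathfrak{sl}_2$-triple $(e,h,f)$ of graded endomorphisms such that $e=N$. The model and its triple are unique up to isomorphism.

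\begin{defi}
A \emph{type} consists of an integer $d\geq1$, of models $(\Delta_\sigma)_{\sigma\in\Sigma}$ of dimension $d$, and of an element $\tau\in E$ such that the class $\tau+\sum_{\sigma,c}c\dim\Delta_{\sigma,c}$ lies in $\QQ/\ZZ$.

Let $\cV$ be the product of the set of types with a set of cardinality $2^{\aleph_0}$. We write $d_v$, $\Delta_\sigma(v)$ and $\tau_v$ for the components of the type of $v\in\cV$. The element $v(1)$ is obtained from $v$ by replacing $\tau_v$ with $\tau_v-nd_v$. For $v,w\in\cV$, put
\[
m(v,w)=nd_vd_w-\sum_\sigma\dim\Hom_\cL(\Delta_\sigma(v),\Delta_\sigma(w))+\mathbf{1}_{w=v}+\mathbf{1}_{w=v(1)} .
\]
\end{defi}

Note that $m(v,w)=m(w,v(1))\geq0$. If $M=\bigoplus_{v\in\cV}M_v$ is a graded vector space, let $M_\sigma=\bigoplus_v\Delta_\sigma(v)\otimes M_v$. This space is graded by $E/\ZZ$ and carries the operators $e$ and $f$.

An endomorphism $\nu$ of $M_\sigma$ has a component in $\End(\Delta_\sigma(v))\otimes\Hom(M_v,M_{v(1)})$. Taking the trace on the first factor gives an element $\tr_v(\nu)\in\Hom(M_v,M_{v(1)})$.

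\begin{defi}\label{defmod}
A \emph{monodromy module} is a finite dimensional $\cV$-graded $E$-vector space $M$, together with:
\begin{itemize}
\item linear maps $x_{w,v,i}:M_v\to M_w$, for $v,w\in\cV$ and $1\leq i\leq m(v,w)$;
\item for each $\sigma$, an endomorphism $\nu_\sigma$ of $M_\sigma$ that preserves the $E/\ZZ$-grading and commutes with $f$.
\end{itemize}
We require that:
\begin{enumerate}
\item there are graded subspaces $0=M^0\subset\dots\subset M^\ell=M$ such that the $x_{w,v,i}$ map $M^k$ into $M^{k-1}$ and $\nu_\sigma$ maps $M^k_\sigma$ into $M^{k-1}_\sigma$;
\item $\sum_\sigma\tr_v(\nu_\sigma)=\sum_{w,i}x_{v(1),w,i}\circ x_{w,v,i}$ for every $v$.
\end{enumerate}
A morphism is a graded linear map that commutes with the $x_{w,v,i}$ and the $\nu_\sigma$.
\end{defi}

With the operator $N=e+\nu_\sigma$, each $M_\sigma$ is an object of $\cL$.

\begin{defi}
A \emph{filtered monodromy module} is a monodromy module $M$ with a filtration on each $M_\sigma$. Its rank is $\sum_vd_v\dim M_v$, and its degree is
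\[
\deg M=\sum_v\tau_v\dim M_v+\sum_{\sigma,\alpha}\alpha\dim\gr_\alpha M_\sigma\in\QQ .
\]
It is \emph{admissible} if $\deg M=0$ and if every submodule, with the induced filtrations, has degree $\geq0$.
\end{defi}

\begin{exem}\label{exdr}
Suppose that every $M_\sigma$ is a trivial object of $\cL$. Then $\nu_\sigma=0$, and the $\Delta_\sigma(v)$ are trivial whenever $M_v\neq0$. For two such indices, $m(v,w)=\mathbf{1}_{w=v}+\mathbf{1}_{w=v(1)}$. We are left with nilpotent maps $M_v\to M_v$ and maps $M_v\to M_{v(1)}$. After changing signs alternately along each orbit of the shift, condition (2) says that they commute. This is the shape of a Weil--Deligne representation: the first maps give the logarithm of the unipotent part of Frobenius, and the second give the monodromy operator.
\end{exem}

\subsection{The equivalence of categories}

A simple object $S$ of $\cA$ has a type, namely $(\rk S,(\Delta_\sigma(S))_\sigma,t_N(S))$.

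\begin{lemm}\label{labels}
There is a type preserving bijection $v\mapsto S_v$ from $\cV$ onto the set of isomorphism classes of simple objects of $\cA$, such that $S_{v(1)}=S_v(1)$.
\end{lemm}

\begin{proof}
By theorem \ref{exist} and unramified twisting, every type occurs. Twisting $S$ by $\mu_\lambda$ with $v_K(\lambda)=0$ preserves its type. Taking determinants shows that the twist is isomorphic to $S$ only if $\lambda^{\rk S}=1$. So each type occurs at least $2^{\aleph_0}$ times. It occurs at most that often, since a continuous cocycle is determined by its values on a countable dense subset of $G_K$.

By \eqref{twist}, the Tate twist acts on types by the shift, and this action of $\ZZ$ is free. We choose a bijection for one type in each orbit and extend it by twisting.
\end{proof}

\begin{theo}\label{equiv}
The category $\cA$ is equivalent to the category of monodromy modules. If $A$ corresponds to $M$, then $\Delta_\sigma(A)\simeq M_\sigma$ functorially, and $t_N(A)=\sum_v\tau_v\dim M_v$.
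\end{theo}

\begin{proof}
We rewrite the triples of corollary \ref{reps}. Realize the $S_v$ as representations of $R$, in such a way that $S_{v(1)}$ is the vector space $S_v$ with the action twisted by $\chi$. For each $\sigma$, identify $S_v$ with the model $\Delta_\sigma(v)$, compatibly with gradings and $\mathfrak{sl}_2$-triples. We use the same identification along each orbit of the shift.

A finite dimensional $R$-module is $Y=\bigoplus_vS_v\otimes M_v$, for a graded space $M$. Our identifications give $Y\simeq M_\sigma$. Under this isomorphism, $(\End Y)^{\sigma}$ is the space of graded endomorphisms that commute with $f$. By Schur's lemma,
\[
(\End Y)_\chi=\bigoplus_v\mathrm{id}_{S_v}\otimes\Hom(M_v,M_{v(1)}),
\]
and the component of $\pr(\nu_\sigma)$ at $v$ is $d_v^{-1}\tr_v(\nu_\sigma)$.

Let $P(v,w)=\Hom_R(P,\Hom(S_v,S_w))$. By \eqref{mult}, its dimension is $m(v,w)$. Given bases $(\xi_{w,v,i})_i$ of these spaces, a map $\rho$ can be written uniquely as $\sum\xi_{w,v,i}\otimes x_{w,v,i}$, with $x_{w,v,i}\in\Hom(M_v,M_w)$.

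The trace identifies $\Hom(S_w,S_{v(1)})$ with $\Hom(S_v,S_w)^\vee(1)$. By proposition \ref{nondeg}, the pairing
\[
P(w,v(1))\times P(v,w)\to E,\qquad\langle\xi',\xi\rangle=\sum\tr\bigl(\xi'(p)\,\xi(q)\bigr),
\]
is therefore perfect. The permutation $(v,w)\mapsto(w,v(1))$ of $\cV\times\cV$ has no finite orbit. We can thus choose the bases, one orbit at a time, so that $\langle\xi_{v(1),w,i'},\xi_{w,v,i}\rangle$ is $-1$ if $i=i'$ and $0$ otherwise. The component of $\sum\rho(p)\rho(q)$ at $v$ is then
\[
-d_v^{-1}\sum_{w,i}x_{v(1),w,i}\circ x_{w,v,i}.
\]
The two conditions of corollary \ref{reps} have become those of definition \ref{defmod}, and the morphisms agree. The formula for $t_N$ follows from additivity.
\end{proof}

\begin{proof}[Proof of theorems A and B]
By proposition \ref{local} and theorem \ref{equiv}, $B$-pairs are equivalent to filtered monodromy modules, compatibly with ranks, degrees and subobjects. By proposition \ref{etale}, the $p$-adic representations correspond to the admissible modules. This proves theorem A.

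The definitions of \S\ref{submod} depend only on $E$ and $\Sigma$, which gives the equivalence of theorem B. The Sen operators, and with them the Hodge--Tate property, can be read from the filtered spaces $M_\sigma$. A $B$-pair is de Rham exactly when every $M_\sigma$ is trivial in $\cL$. It is trianguline exactly when $d_v=1$ for all $v$ with $M_v\neq0$.
\end{proof}

\appendix
\section{List of notation}

The main symbols are grouped by the place where they are defined.

\smallskip
\noindent Introduction: $K$, $n$, $E$, $\Sigma$.

\noindent \S1: $\chi$, $\cA$, $\cL$, $T$, $\Lambda$, $\Delta_\sigma$, $\deg$, $t_N$, $Q(A)$.

\noindent \S2.1: $\Pi$, $U$, $R$, $\uu$, $\iota_\sigma$, $T_\sigma$, $N_\sigma$, $e_\sigma$, $f_\sigma$, $\nu_\sigma$, $\pr$, $Y^{\sigma}$, $C_\sigma$, $c_\sigma$, $j$, $P$, $z$.

\noindent \S2.2: $s$, $\omega$.

\noindent \S3: $\cR^r_F$, $\cH_F$, $\nabla$, $\cG_F$, $a(\eta)$, $V_x$, $\Theta_\sigma$, $\mu_\lambda$.

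\noindent \S4: $\cV$, $d_v$, $\tau_v$, $v(1)$, $m(v,w)$, $M_\sigma$, $\tr_v$, $S_v$.

\end{document}
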